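# Instability of nearly Kähler 6-manifolds without harmonic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact strict nearly Kähler 6-manifold with $b_2+b_3>0$ is known to be linearly unstable. We remove the Betti number hypothesis when the isometry group has dimension at least 5. In this class exactly two manifolds are linearly stable: the round sphere and a $\mathbb Z_3$-quotient of the flag manifold. In particular the Foscolo–Haskins 6-sphere is unstable. Every inhomogeneous simply connected example of cohomogeneity one has coindex at least $b_2+b_3+3$. We also prove the Foscolo–Haskins conjecture for $\mathbb{CP}^3$ and $S^2\times S^4$.

## 1. Introduction

A *Gray manifold* is a compact connected strict nearly Kähler 6-manifold $(M,g,J)$, scaled so that $\mathrm{Ric}=5g$. All Laplacians have the sign of $\nabla^*\nabla$. The *coindex* of $g$ is the number of eigenvalues below $10$, with multiplicity, of the Lichnerowicz Laplacian $\Delta_L$ on transverse traceless (TT) tensors.

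The metric is *linearly unstable* if its coindex is positive, and *linearly stable* otherwise. Linear instability implies instability for Perelman's $\nu$-entropy and dynamical instability under the Ricci flow [Kr].

The known simply connected Gray manifolds are the homogeneous spaces $S^6$, $S^3\times S^3$, $\mathbb{CP}^3$ and $\mathbb F=SU(3)/T^2$, and the cohomogeneity one structures of Foscolo and Haskins [FH] on $S^6$ and $S^3\times S^3$. The best previous results on their stability are the following.

* Semmelmann, C. Wang and M. Wang [SWW] proved that every Gray manifold has coindex at least $b_2+b_3$.
* Schwahn [Sc] proved that equality holds for the simply connected homogeneous examples.
* Solé-Farré [SF] proved that the Foscolo–Haskins $S^3\times S^3$ has coindex at least $4$.

See [SS, §8] for a survey. None of these results gives instability for a rational homology sphere. To my knowledge, the case of the Foscolo–Haskins $S^6$ was open.

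Let $\mathbb F/\mathbb Z_3$ be the quotient of $\mathbb F$ by the subgroup of order 3 of the Weyl group, acting on the right.

**Theorem A.** *Let $M$ be a Gray manifold with $b_2+b_3>0$ or $\dim\mathrm{Isom}(M,g)\ge5$.*

1. *$M$ is linearly stable if and only if it is the round $S^6$ or $\mathbb F/\mathbb Z_3$.*
2. *$M$ is dynamically unstable unless it is the round $S^6$.*

Part 1 is false if 5 is replaced by 4 (Remark 8).

Write $\mathcal E(\nu)$ for the space of coclosed primitive $(1,1)$-forms with Hodge eigenvalue $\nu$.

**Theorem B.** *Let $M$ be an inhomogeneous simply connected Gray manifold of cohomogeneity one. Then $\mathcal E(\nu)\ne0$ for some $\nu\in(0,2)$. The operator $\Delta_L$ has a TT eigenvalue in each of $[\frac{15}4,4)$, $(4,6)$ and $(6,10)$, and*
$$\operatorname{coindex}(g)\ge b_2+b_3+3 .$$

So the Foscolo–Haskins $S^6$ has coindex at least 3, and their $S^3\times S^3$ has coindex at least 5. Every known simply connected Gray manifold other than the round sphere is therefore linearly unstable. Among simply connected examples of cohomogeneity at most one, equality in the bound of [SWW] characterises the homogeneous ones.

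The proof requires the following statement, which was conjectured in [FH].

**Theorem C.** *There is no cohomogeneity one strict nearly Kähler structure on $S^2\times S^4$. The only one on $\mathbb{CP}^3$ is the homogeneous one.*

We do not settle the stability of rational homology spheres with smaller isometry group, nor the uniqueness conjectured in [FH] on $S^6$ and $S^3\times S^3$.

The Foscolo–Haskins metrics are not explicit, so the proof uses only sign information, which is obtained in §§3–4. In §5 a gauge invariance removes the constraint that test forms be coclosed. In §6 we construct a test form. No numerical input is used.

## 2. Quoted results

**(Q1) Symmetry** [MNS, Bu]. On a Gray manifold other than the round sphere, every Killing field preserves $J$, and hence the $SU(3)$-structure. The simply connected homogeneous Gray manifolds are the four listed above.

**(Q2) Spectrum** [MS; Sc, Lemmas 3.1 and 3.2]. The Hodge Laplacian preserves the space of coclosed primitive $(1,1)$-forms. For $0<\epsilon<\frac{25}4$ with $\epsilon\ne6$, the TT eigenspace of $\Delta_L$ with eigenvalue $10-\epsilon$ is isomorphic to
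$$\mathcal E(7-\epsilon+\sqrt{25-4\epsilon})\oplus\mathcal E(7-\epsilon-\sqrt{25-4\epsilon})\oplus\mathcal E(6-\epsilon).$$
For $\epsilon=\frac{25}4$ it is isomorphic to $\mathcal E(\frac34)$. Harmonic 3-forms inject into the eigenspace with eigenvalue 4. Harmonic 2-forms inject into the eigenspace with eigenvalue 6, by $\beta\mapsto\beta(J\cdot,\cdot)$.

**(Q3) The flag manifold** [MS, Sc]. The coindex of $\mathbb F$ is 2. Its TT eigenspace with eigenvalue 10 is the adjoint representation of $SU(3)$. Koiso's cubic obstruction does not vanish identically on this eigenspace.

**(Q4) Cohomogeneity one** [PS; FH, Proposition 3.9 and Theorems 4.4, 4.5]. See also [SF, §2]. Let $M$ be a simply connected Gray manifold of cohomogeneity one, other than the round sphere. The acting group may be taken to be $SU(2)^2$. The principal orbits $SU(2)^2/\Delta U(1)$ are parametrised by arc length $t\in(0,T)$. Each of the two singular orbits is $S^2$ or $S^3$. If both are $S^2$, then $M$ is diffeomorphic to $\mathbb{CP}^3$ or $S^2\times S^4$. Otherwise it is diffeomorphic to $S^6$ or $S^3\times S^3$.

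The principal orbit carries an invariant 1-form $\eta^{se}$ and invariant 2-forms $\omega^{se}_0,\dots,\omega^{se}_3$ with
$$d\eta^{se}=-2\omega_1^{se},\qquad d\omega_0^{se}=0,\qquad d\omega_2^{se}=3\eta^{se}\wedge\omega_3^{se}.$$
Let $\varepsilon_0,\varepsilon_1,\varepsilon_2$ be the standard basis of $\mathbb R^{1,2}$, with $\varepsilon_0$ timelike. The structure is given by functions $\lambda,\mu>0$ and an orthonormal frame $(w,x,y)$ of $\mathbb R^{1,2}$, all depending on $t$. Here $w$ is timelike, $x_2=-\lambda$ and $y_1=\mu/\lambda$. The vectors $u=\mu x$ and $v=\lambda\mu y$ satisfy
$$\lambda u'=-3v+2\lambda^2\varepsilon_1,\qquad v'=4\lambda u-3\lambda^{-1}u_2\,\varepsilon_2. \tag{1}$$
With sums over $i=0,1,2$, put
$$\eta=\lambda\eta^{se},\quad \omega_0=\mu\sum w_i\omega_i^{se},\quad \omega_1=\mu\sum x_i\omega_i^{se},\quad \omega_2=-\mu\omega_3^{se},\quad \omega_3=\mu\sum y_i\omega_i^{se}.$$
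The fundamental form is $\omega=\eta\wedge dt+\omega_1$. On $\ker\eta\cap\ker dt$ the forms $\omega_i$ are orthogonal with $|\omega_i|^2=2$. The form $\omega_0$ is anti-self-dual and the other three are self-dual. The volume density is proportional to $V=\lambda\mu^2$.

If $t$ is the distance from a singular orbit, then $\lambda$ and $\mu$ extend smoothly to $t=0$ as follows.

* At $S^2$: $\lambda=\frac32t+\cdots$ and $\mu=\sqrt3\,at+\cdots$ are odd, for some $a>0$.
* At $S^3$: $\lambda=b+\cdots$ is even and $\mu=2bt+\cdots$ is odd, for some $b>0$.

The parameter $a$ or $b$ determines the metric. The values $a=\sqrt3$ and $b=\frac32$ give the round sphere. The values $a=\frac{\sqrt3}2$ and $b=1$ give the homogeneous $\mathbb{CP}^3$ and $S^3\times S^3$ respectively.

**In §§3–6, $M$ is as in (Q4) and is not homogeneous.**

## 3. The reduced equations

Put
$$p=\frac{\lambda'}\lambda,\quad q=\frac{\mu'}\mu-\frac{\lambda'}\lambda,\quad A=p+q,\quad B=2p+q,\quad P=\frac{2\lambda w_1}\mu,\quad S=\frac{3w_2}\lambda .$$
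Expanding (1) in the frame $(w,x,y)$ gives
$$\frac{2\lambda}\mu\varepsilon_1=-Pw+Ax+2y,\qquad \frac3\lambda\varepsilon_2=-Sw-3x+By, \tag{2}$$
$$w'=-Px-Sy,\qquad x'=-Pw-y,\qquad y'=-Sw+x. \tag{3}$$
Differentiating (2) and using (3), we obtain
$$\begin{gathered}PS=p-q,\qquad P'=-(p+2q)P-2S,\qquad S'=-(3p+q)S+3P,\\ A'=-qA-P^2-2,\qquad B'=-pB-S^2-3.\end{gathered} \tag{4}$$
The mean curvature $\ell=V'/V=A+B$ is strictly decreasing, since $\ell'=-p^2-A^2-P^2-S^2-5$.

System (4) is invariant under $(P,S)\mapsto(-P,-S)$. It is also invariant under the *reversal* $t\mapsto T-t$, combined with a change of sign of $p$, $q$ and exactly one of $P,S$.

Define
$$F=P-Sp,\quad G=S+Pq,\quad \sigma=P^2-1,\quad \tau=S^2-1,\quad U=PF,\quad Z=SG.$$
The relation $PS=p-q$ gives
$$P\tau=-F-Sq,\qquad S\sigma=Pp-G,\qquad U+Z=1-\sigma\tau=S^2-P^2\tau=P^2-S^2\sigma. \tag{5}$$
The differential equations in (4) become
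$$P'=-pP-2G,\quad S'=-qS+3F,\quad p'=-1-p^2+U-Z,\quad q'=-1-q^2-2U+Z.$$
Together with (5), these yield
$$\begin{aligned}F'&=-5pF+\tau G, & \tau'&=2PS\,\tau+8SF,\\ G'&=-4qG-2\sigma F,\qquad & \sigma'&=-2PS\,\sigma-6PG.\end{aligned} \tag{6}$$

**Lemma 1.** *After possibly replacing $(P,S)$ by $(-P,-S)$, the following hold as $t\to0$.*

*(a) At an orbit $S^2$, we have $P=t^{-1}+O(t)$, $S\to1$ and $G\to G_0\notin\{0,1\}$. Moreover*
$$\tau\sim(1-G_0)t^2,\qquad F\sim\tfrac18G_0(1-G_0)t^3.$$

*(b) At an orbit $S^3$, we have $S=-t^{-1}+O(t)$, $P\to1$ and $F\to F_0\notin\{0,1\}$. Moreover*
$$\sigma\sim(1-F_0)t^2,\qquad G\sim-\tfrac27F_0(1-F_0)t^3.$$

*Proof.* Taking norms in (2) gives
$$4\lambda^2/\mu^2=4+A^2-P^2,\qquad 9/\lambda^2=9+B^2-S^2.$$

(a) Here $p=t^{-1}+O(t)$ and $q=O(t)$ are odd. After fixing the sign, $P=t^{-1}+O(t)$ is odd and $S=(p-q)/P=1+O(t^2)$ is even. So $F$ is smooth and odd, and $G$ is smooth and even.

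The equation for $G'$ forces $F=O(t^3)$. Then (5) gives $\tau=(1-G_0)t^2+O(t^4)$, and the equation for $F'$ gives the cubic coefficient of $F$. Letting $t\to0$ in
$$4\lambda^2/\mu^2=4+P^2\tau+4S(G-S)+4q^2$$
gives $3/a^2=1+3G_0$. So $G_0=0$ and $G_0=1$ correspond to the two homogeneous values of $a$.

(b) Here $p=O(t)$ and $q=t^{-1}+O(t)$. As before, $S=-t^{-1}+O(t)$ is odd, $P=1+O(t^2)$ is even, $F$ is smooth and even, and $G$ is smooth and odd.

The equation for $F'$ forces $G=O(t^3)$. The expansions follow from (5) and the equation for $G'$. Letting $t\to0$ in
$$9/\lambda^2=9+S^2\sigma-6P(P-F)+9p^2$$
gives $9/b^2=4+5F_0$. So $F_0=0$ and $F_0=1$ correspond to the two homogeneous values of $b$. ∎

## 4. Sign analysis and proof of Theorem C

We use three elementary facts.

* Each of the pairs $(P,S)$, $(F,G)$, $(\tau,F)$, $(\sigma,G)$ solves a homogeneous linear system and is not identically zero. So the two members of a pair never vanish together.
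* We have $(PS)'=-2S^2$ where $P=0$, and $(PS)'=3P^2$ where $S=0$. So, as $t$ increases, $PS$ can cease to be positive only at a zero of $P$, and can cease to be negative only at a zero of $S$.
* A linear $2\times2$ system with nonnegative off-diagonal coefficients preserves the open positive and negative quadrants in forward time. We call such a system *cooperative*.

Set $H=(Z-U)(Z+2U)$. This function is unchanged by the symmetries of (4). Note that $H>0$ implies $G\ne0$, and $H<0$ implies $F\ne0$. By Lemma 1,
$$H\to G_0^2>0\ \text{ at an orbit }S^2,\qquad H\to-2F_0^2<0\ \text{ at an orbit }S^3. \tag{7}$$

**Lemma 2.** *At a zero of $H$ where $PS\neq0$, the derivative $H'$ is nonzero and has the sign of $PS$. Moreover, $PS$ vanishes somewhere in $(0,T)$, and $H\cdot PS>0$ before the first zero of $PS$.*

*Proof.* From (5) and (6),
$$U'=-6pU-qZ-3FG,\qquad Z'=-5qZ-2pU+5FG.$$
Consider a zero of $H$ with $PS\ne0$. There $FG=UZ/(PS)$, and $Z\ne0$ because $(F,G)\ne(0,0)$. Using $p-q=PS$ and $U+Z=P^2+S^2-P^2S^2$, we find
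$$H'=\frac{12Z^2(P^2+S^2)}{PS}\ \text{ if }Z=U,\qquad H'=\frac{3Z^2(P^2+S^2+6P^2S^2)}{2PS}\ \text{ if }Z=-2U.$$
This proves the first claim.

By Lemma 1 and (7), $H\cdot PS>0$ near $t=0$. By the first claim, this persists as long as $PS\ne0$. By reversal, $H\cdot PS<0$ near $T$. Hence $PS$ has a zero. ∎

**Lemma 3.** *Suppose the orbit at $t=0$ is $S^2$, with signs as in Lemma 1.*

*(a) $P$ has a first zero $t_1$, and $\tau F>0$ at $t_1$.*

*(b) $\ell<0$ at every zero of $S$.*

*Proof.* (a) Initially $P,S>0$. So the first zero $t_1$ of $PS$ is a zero of $P$, and $H>0$ on $(0,t_1)$. Thus $G\neq0$ on this interval. Since $G(t_1)=S(t_1)>0$, we get $G>0$ on $(0,t_1]$ and $G_0>0$.

The system (6) for $(\tau,F)$ is therefore cooperative on $(0,t_1]$. By Lemma 1, both $\tau$ and $F$ have the sign of $1-G_0$ on this interval.

(b) Note that $\ell=5p$ wherever $PS=0$. If $G_0<1$, then $-Sp=F>0$ at $t_1$, so $\ell(t_1)<0$. All zeros of $S$ come after $t_1$ and $\ell$ is decreasing, so the claim follows.

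Now suppose $G_0>1$, and let $t_2$ be the first zero of $S$, if there is one. We claim that $\tau<0$ and $F<0$ on $(0,t_2)$. This holds near $0$. At a first failure there are two cases.

* If $\tau=0$ and $F<0$, then $\tau'=8SF<0$.
* If $F=0$ and $\tau<0$, then $SG=S^2-P^2\tau>0$ by (5). So $F'=\tau G<0$.

Both are impossible for a function reaching zero from below. This proves the claim.

Consider
$$K=G+2pF-S^3=3pP-S(2p^2+P^2+\tau).$$
Differentiation gives
$$K'=(2p\tau-4q-2SF)K+S^2\tau(P+2pS)-SF(2S^3+8S+6pP+8p^2S).$$
In the last two terms, substitute the identities
$$(P^2+S^2)\tau=(2pS-P)F-SK,\qquad 6pP=2K+2S(2p^2+P^2+\tau).$$
The result is
$$K'=\kappa K-S^2F\left(6+4S^2+2P^2+12p^2-\frac{4p^2S^2-P^2}{P^2+S^2}\right),$$
where
$$\kappa=2p\tau-4q-4SF-\frac{S^3(P+2pS)}{P^2+S^2}$$
is continuous on $(0,T)$.

The large bracket is positive, so $K'\ge\kappa K$ on $(0,t_2]$. Since $K\to G_0-1>0$ as $t\to0$, we get $3pP=K>0$ at $t_2$. Also $3P(t_2)=S'(t_2)\le0$. Hence $p(t_2)<0$, and $\ell<0$ on $[t_2,T)$. ∎

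**Proof of Theorem C.** Suppose $M$ is inhomogeneous and both singular orbits are $S^2$. Reversal changes the sign of $\ell$. So Lemma 3(b), applied from both ends, shows that $S$ has no zero. Thus $S>0$.

Since $P'=-2S<0$ at each zero of $P$, the point $t_1$ is its only zero. The reversal that fixes $S$ also fixes $\tau$ and changes the sign of $F$. So Lemma 3(a), applied from both ends, gives both $\tau F>0$ and $\tau F<0$ at $t_1$. This is a contradiction.

Hence every example with two orbits $S^2$ is homogeneous. The theorem follows from (Q1) and (Q4). ∎

**Lemma 4.** *Suppose the orbit at $t=0$ is $S^3$, with signs as in Lemma 1. Then $P$ has a first zero $t_1$, and $S(t_1)>0$. On $(0,t_1)$ we have*
$$0<P<1,\qquad G>0.$$

*Proof.* **Step 1: up to the first zero of $S$.** Initially $P>0>S$. So the first zero $t_0$ of $PS$ is a zero of $S$, and $H<0$ on $(0,t_0)$. Thus $F\ne0$ on this interval. Since $F(t_0)=P(t_0)>0$, we get $F>0$ on $(0,t_0]$ and $F_0>0$.

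The system for $(\sigma,-G)$ is therefore cooperative on $(0,t_0]$. By Lemma 1, both $\sigma$ and $-G$ have the sign of $1-F_0$ there. In particular $\sigma G<0$ at $t_0$.

**Step 2: $P$ has a zero.** Otherwise $S'=3P>0$ at each zero of $S$, so $t_0$ is its only zero. Then $PS>0$ near $T$, so the second singular orbit is also $S^3$. The reversal that fixes $P$ also fixes $\sigma$ and changes the sign of $G$. Step 1 from the other end then gives $\sigma G>0$ at $t_0$, a contradiction.

Let $t_1>t_0$ be the first zero of $P$. Then $S>0$ on $(t_0,t_1]$, and $G(t_1)=S(t_1)>0$.

**Step 3: $F_0>1$.** Otherwise $\sigma>0>G$ at $t_0$, and $G$ has a first zero $t_*$ in $(t_0,t_1)$. On $[t_0,t_*]$ we have $\sigma'\ge-2PS\sigma$, so $\sigma>0$. From $0\le G'(t_*)=-2\sigma F$ and $F(t_*)\neq0$ we get $F(t_*)<0$.

So $F$ vanishes at some point of $(t_0,t_*)$, and there $H=Z^2>0$. Since $PS>0$ on $(t_0,t_1)$, Lemma 2 gives $H(t_*)>0$. This contradicts $G(t_*)=0$.

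**Step 4.** We now have $\sigma<0<G$ on $(0,t_0]$. At a first failure in $(t_0,t_1)$ there are two cases.

* If $\sigma=0$ and $G>0$, then $\sigma'=-6PG<0$. This is impossible, since $\sigma$ reaches zero from below.
* If $G=0$ and $\sigma<0$, then $PF=P^2-S^2\sigma>0$ by (5). So $G'=-2\sigma F>0$. This is impossible, since $G$ reaches zero from above. ∎

## 5. Removing the coclosed condition

Let $\mathcal V$ be the space of smooth invariant primitive $(1,1)$-forms on $M$, and let $\mathcal C\subset\mathcal V$ consist of the coclosed ones. The principal isotropy group acts as a circle in $SU(2)\subset SU(3)$, so it fixes a 2-dimensional subspace of $\mathfrak{su}(3)$. Hence, as in [SF], the elements of $\mathcal V$ have the form
$$\beta=f(t)\,\omega_0+k(t)\,(\omega_1-2\eta\wedge dt).$$
Any $f,k\in C_c^\infty(0,T)$ define an element of $\mathcal V$.

By (2) and (3),
$$\begin{aligned}d\eta&=p\,dt\wedge\eta+P\omega_0-A\omega_1-2\omega_3,\\ d\omega_0&=dt\wedge(A\omega_0-P\omega_1-S\omega_3)-S\,\eta\wedge\omega_2,\\ d\omega_1&=dt\wedge(A\omega_1-P\omega_0-\omega_3)+3\,\eta\wedge\omega_2.\end{aligned}$$
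Therefore
$$d\beta=c\,dt\wedge\omega_0+D\,dt\wedge\omega_1+e\,(dt\wedge\omega_3+\eta\wedge\omega_2),$$
where
$$c=f'+Af-3Pk,\qquad D=k'+3Ak-Pf,\qquad e=3k-Sf.$$
Since $*\beta=-\beta\wedge\omega$ and $\beta\wedge d\omega=0$, we have $\delta\beta=\pm2D\eta$.

Define a quadratic form on $\mathcal V$ by
$$Q_\Lambda(\beta)=\int_0^TV\,\big(c^2+2e^2-\Lambda(f^2+3k^2)\big)\,dt.$$
On $\mathcal C$ it is a fixed positive multiple of $\|d\beta\|^2-\Lambda\|\beta\|^2$.

**Proposition 5.** *If $Q_2(\beta)<0$ for some $\beta\in\mathcal V$, not necessarily coclosed, then $\mathcal E(\nu)\ne0$ for some $\nu\in[0,2)$.*

*Proof.* Let $\pi$ be the orthogonal projection onto primitive $(1,1)$-forms. For a smooth invariant function $z$ on $M$, put $\zeta=z'$. The form $\zeta\eta=\pm Jdz$ is smooth. So $\beta_z=\pi\,d(\zeta\eta)$ lies in $\mathcal V$, and it is $L^2$-orthogonal to $\mathcal C$. By (4), its coefficients are
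$$f_z=P\zeta,\qquad 3k_z=\zeta'-q\zeta,\qquad c_z=-2S\zeta,\qquad e_z=\zeta'-p\zeta,$$
$$3D_z=(\zeta'+\ell\zeta+6z)'=(6z-\Delta z)'.$$

*Decomposition.* For $\beta\in\mathcal V$, the form $D\,dt=\pm\frac12J\delta\beta$ is smooth and closed. So $3D\,dt=d\psi$ for a smooth invariant function $\psi$. Since $M$ is not round, the Lichnerowicz–Obata theorem shows that 6 is not an eigenvalue of $\Delta$ on functions. Thus $6z-\Delta z=\psi$ has a unique solution, which is invariant, and $\beta-\beta_z\in\mathcal C$. This gives an orthogonal decomposition $\mathcal V=\mathcal C\oplus\{\beta_z\}$.

*Gauge invariance of $Q_6$.* For any $\beta\in\mathcal V$,
$$\begin{aligned}V\,(c_zc+2e_ze-6f_zf-18k_zk)={}&(Vc_zf)'-Vf\,(c_z'+Bc_z+2Se_z+6f_z)\\&+3Vk\,(2e_z-Pc_z-6k_z).\end{aligned}$$
The last two brackets vanish by (4). The functions $c_z$ and $f$ are bounded, because $d\beta_z$ and $\beta$ are smooth. Also $V\to0$ at both ends. So $\beta_z$ lies in the kernel of the bilinear form associated with $Q_6$.

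Put $\hat\beta=\beta-\beta_z\in\mathcal C$. Then $Q_6(\hat\beta)=Q_6(\beta)$ and $\|\hat\beta\|\le\|\beta\|$. Since $Q_2-Q_6$ is a positive multiple of the squared norm, $Q_2(\hat\beta)\le Q_2(\beta)<0$.

*Conclusion.* The operator $\pi\Delta$ on primitive $(1,1)$-forms is elliptic, self-adjoint and equivariant. By (Q2) it preserves $\mathcal C$ and equals $\Delta$ there. By self-adjointness it also preserves the other summand of $\mathcal V$. Hence $\mathcal C$ has an $L^2$-basis of eigenforms of $\Delta$. Since $Q_2(\hat\beta)<0$, one of them has eigenvalue below 2. ∎

## 6. The test form

Put
$$N=1+\tfrac34P^2,\qquad E=A-\tfrac32PS=\tfrac12(5q-p).$$
Given $f\in C_c^\infty(0,T)$, choose
$$k=\frac{P(f'+Af)+2Sf}{4N}.$$
This minimises the integrand of $Q_2$ pointwise and gives
$$Q_2(\beta)=I(f):=\int_0^TV\left(\frac{(f'+Ef)^2}N-(2+S^2)f^2\right)dt. \tag{8}$$
The Riccati expression associated with $I$ is
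$$R[\varphi]=\varphi'+(4p-3q)\varphi-N\varphi^2-2-S^2,$$
where $4p-3q=\ell-2E$. It is unchanged by $(P,S)\mapsto(-P,-S)$. It is also unchanged by reversal, provided $\varphi$ changes sign.

**Lemma 6.** *In the situation of Lemma 4, there is a smooth function $\varphi$ on $(0,t_1]$ such that*
$$R[\varphi]<0\ \text{ on }(0,t_1),\qquad \varphi(t_1)=0,\qquad \varphi=-2t^{-1}+O(t)\ \text{ as }t\to0.$$

*Proof.* On $(0,t_1)$ put $\theta=S/P$, $\Pi=P^2$ and $\gamma=G/P$. By Lemma 4, $0<\Pi<1$ and $\gamma>0$. We have $q=\gamma-\theta$ and $p=q+\Pi\theta$. So (4) gives
$$\theta'=3+(3-2\Pi)\theta^2-\gamma\theta,\qquad \Pi'=2\Pi\big((1-\Pi)\theta-3\gamma\big),\qquad 4p-3q=\gamma-\theta+4\Pi\theta.$$
Define
$$m=1+\Pi-\tfrac13\Pi^2,\qquad s=\sqrt{\theta^2+m},\qquad \varphi=\theta-s.$$
Near $t=0$ we have $\theta=-t^{-1}+O(t)$, which gives the stated expansion. Near $t_1$,
$$\varphi=-\frac{mP}{S+\sqrt{S^2+mP^2}},$$
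which is smooth and vanishes at $t_1$.

Write $\dot m=dm/d\Pi=1-\frac23\Pi$ and $\xi=-\theta/s\in(-1,1)$. Then
$$\varphi=-(1+\xi)s,\qquad (1-\xi^2)s^2=m,\qquad \varphi'=(1+\xi)\theta'-\frac{\dot m\,\Pi'}{2s}.$$
Substituting, we obtain
$$R[\varphi]=\frac\gamma s(3\Pi\dot m-m)-(m-1)(1+3\xi)+\Pi(1-\Pi)\dot m\,\xi+\Pi m\left(2\xi-\frac14-\frac1{2(1+\xi)}\right).$$
The first term is negative, because $3\Pi\dot m-m=-(1-\Pi)^2-\frac23\Pi^2$. Also $\frac1{2(1+\xi)}>\frac14$. Therefore $R[\varphi]<\Pi\,L(\xi)$, where
$$L(\xi)=-(1-\tfrac13\Pi)(1+3\xi)+(1-\Pi)\dot m\,\xi+m\,(2\xi-\tfrac12).$$
The function $L$ is affine in $\xi$, and
$$L(1)=\tfrac16(\Pi^2+7\Pi-9)<0,\qquad L(-1)\le2-\tfrac52m<0.$$
So $L<0$ on $[-1,1]$. ∎

**Proposition 7.** *There is a function in $C_c^\infty(0,T)$ on which $I$ is negative.*

*Proof.* Between each singular orbit $S^3$ and the nearest zero of $P$, define $\varphi$ by Lemma 6, using reversal at the end $t=T$. These intervals have disjoint interiors. Set $\varphi=0$ elsewhere, and note that $R[0]=-2-S^2$. Then $\varphi$ is continuous and piecewise smooth on $(0,T)$, and $R[\varphi]<0$ away from at most two points.

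Let $f>0$ solve $f'=-(E+N\varphi)f$. Let $t$ denote for the moment the distance from either singular orbit.

* At $S^3$, $f'/f=(-\frac52+\frac72)t^{-1}+O(t)$. So $f=O(t)$.
* At $S^2$, $f'/f=\frac12t^{-1}+O(t)$. So $f=O(t^{1/2})$.

Thus $f$ is bounded. For $\chi\in C_c^\infty(0,T)$, the integrand of $I(\chi f)$ equals
$$\frac{Vf^2\chi'^2}N+V\chi^2f^2R[\varphi]-(V\chi^2f^2\varphi)'.$$
This is Picone's identity. The last term integrates to zero.

Choose $\chi=1$ on $[2\epsilon,T-2\epsilon]$, with $|\chi'|\le2/\epsilon$. Since $V=O(t^2)$ at each end, the first term contributes $O(\epsilon)$. The integral of the second term is bounded above by a negative constant independent of small $\epsilon$. So $I(\chi f)<0$ for small $\epsilon$. Finally, approximate $\chi f$ in $C^1$ by smooth functions supported in a fixed compact subinterval. ∎

## 7. Proofs of Theorems B and A

**Proof of Theorem B.** By (8) and Propositions 5 and 7, $\mathcal E(\nu)\ne0$ for some $\nu\in[0,2)$. By Theorem C and (Q4), $M$ is diffeomorphic to $S^6$ or $S^3\times S^3$. So $b_2=0$, and hence $\nu>0$.

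Put $r=\sqrt{1+4\nu}\in(1,3)$. For $\epsilon=5-\nu\mp r$ we have $25-4\epsilon=(r\pm2)^2$, and $\nu$ is one of the two numbers $7-\epsilon\pm\sqrt{25-4\epsilon}$. Apply (Q2) with these two values of $\epsilon$ and with $\epsilon=6-\nu$. It gives the TT eigenvalues
$$5+\nu-r\in[\tfrac{15}4,4),\qquad 4+\nu\in(4,6),\qquad 5+\nu+r\in(6,10).$$
Harmonic forms give $b_2+b_3$ further independent eigentensors, with eigenvalues 6 and 4. ∎

**Proof of Theorem A.** The round sphere is linearly stable, and the case $b_2+b_3>0$ is [SWW]. So assume that $M$ is not round, that $b_2=b_3=0$, and that $\mathsf G=\mathrm{Isom}_0(M,g)$ has dimension at least 5. The Euler characteristic of $M$ is then 2.

*Step 1: the cohomogeneity $d$ of $\mathsf G$ is at most one.* By (Q1), the isotropy groups embed in $SU(3)$. A maximal torus has a fixed point, because the Euler characteristic is nonzero. So $\mathsf G$ has rank at most 2. It is therefore semisimple, of dimension 6, 8, 10 or 14.

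A principal isotropy group fixes the $d$-dimensional normal space pointwise. If $d\ge3$, it fixes a complex 2-plane pointwise and is trivial, so $\dim\mathsf G\le3$. If $d=2$, it lies in $SU(2)$ and has dimension 0, 1 or 3, so $\dim\mathsf G\in\{4,5,7\}$. Both cases are impossible.

*Step 2: $M$ is linearly unstable or is $\mathbb F/\mathbb Z_3$.* The universal cover $\tilde M$ has cohomogeneity at most one and Euler characteristic $2|\pi_1M|$. By (Q1) and (Q4), there are three possibilities.

* $|\pi_1M|=1$. Then $M$ is an inhomogeneous $S^6$, and it is linearly unstable by Theorem B.
* $|\pi_1M|=2$. Then $\tilde M=\mathbb{CP}^3$ by Theorem C. The deck transformation preserves orientation, so it acts trivially on $H^2$. This contradicts $b_2(M)=0$.
* $|\pi_1M|=3$. Then $\tilde M=\mathbb F$, whose Killing algebra $\mathfrak{su}(3)$ has no proper subalgebra of dimension at least 5. So the deck group commutes with $SU(3)$, and hence lies in the Weyl group $N(T^2)/T^2$. Thus $M=\mathbb F/\mathbb Z_3$.

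*Step 3: $\mathbb F/\mathbb Z_3$ is a linearly stable Gray manifold.* The group $\mathbb Z_3$ acts freely and isometrically. It cyclically permutes the root spaces indexed by $(12),(23),(31)$. These span $T^{1,0}\mathbb F$, so the action preserves $J$.

By (Q2) and (Q3), the TT eigentensors on $\mathbb F$ with eigenvalue below 10 are exactly the tensors $\beta(J\cdot,\cdot)$ with $\beta$ a harmonic 2-form. The group $\mathbb Z_3$ acts on $H^2(\mathbb F;\mathbb R)\cong\mathfrak t^*$ by a rotation of order 3. So none of these eigentensors descends to the quotient. This proves part 1.

*Step 4: dynamical instability.* By [Kr], a non-round Einstein metric is dynamically unstable if it does not locally maximise the total scalar curvature $\mathcal S$ among constant scalar curvature metrics of the same volume. This covers all linearly unstable metrics. For $\mathbb F/\mathbb Z_3$ we use the third variation, as is done for symmetric spaces in [HSS].

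The group $\mathbb Z_3$ commutes with $SU(3)$. So it acts by real scalars, and hence trivially, on the eigenspace $\mathfrak{su}(3)$ in (Q3). Write $\mathcal R$ for the trace-free Ricci tensor as a function of the metric. By (Q3), $\mathbb F/\mathbb Z_3$ carries a TT tensor $h$ with $\Delta_Lh=10h$ whose Koiso obstruction $\Phi=(\mathcal R''(h,h),h)_{L^2}$ is nonzero.

By [Be, Theorem 4.44], $h$ is tangent to a curve $g_s$ of constant scalar curvature metrics of fixed volume. We have $\mathcal R'(h)=0$, and $h$ is orthogonal to the image of $\mathcal R'$. Therefore
$$\frac d{ds}\mathcal S(g_s)=-\big(\mathcal R(g_s),\dot g_s\big)_{L^2(g_s)}=-\tfrac12\Phi s^2+O(s^3).$$
So $g$ is not a local maximum. This proves part 2. ∎

**Remark 8.** Let $g_0=\mathrm{diag}(\alpha,\alpha,\alpha^{-2})$ with $\alpha=e^{2\pi i/9}$, and let $n$ be the permutation matrix of a 3-cycle. The map $xT^2\mapsto g_0xnT^2$ is an automorphism of $\mathbb F$ of order 3. It has no fixed point, because every element of $T^2n^{-1}$ has three distinct eigenvalues and $g_0$ does not. By the argument of Step 3, the quotient is linearly stable. Its Killing algebra is the centraliser $\mathfrak u(2)$ of $g_0$, which has dimension 4. So the bound 5 in Theorem A(1) cannot be lowered.
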